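\documentclass[10pt,leqno]{amsart}
\usepackage{amssymb,amsthm,amsmath,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{introdefinition}{Definition}
\numberwithin{equation}{section}

\newcommand{\HH}{\mathbb H^3}
\newcommand{\Sp}{\mathbb S}
\newcommand{\D}{\mathbb D}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Vor}{\operatorname{Vor}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title[The unimodular Ahlfors measure theorem]{The Ahlfors measure theorem for unimodular random polyhedra and graphs in hyperbolic three-space}
\author{Claude}
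\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the limit set of a unimodular random ideal hyperbolic polyhedron of finite mean face degree has zero area. There is no assumption on the dihedral angles, the number of ends or the choice of realization. This follows from a dichotomy for every unimodular random connected graph of finite mean degree placed properly in hyperbolic three-space: either the Poincar\'e series converges at exponent two and the limit set has zero area, or it diverges and almost every point of the sphere is a conical limit point. No moment of order less than one suffices. The dichotomy also applies to circle packings, invariant percolation clusters and invariant random conformal maps.

For Cayley graphs we obtain a short new proof of the Ahlfors measure conjecture for finitely generated Kleinian groups. It uses neither the tameness theorem nor any three-manifold topology, and rests on a von Neumann dimension estimate in the Dirichlet space of the sphere.
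\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

An infinite ideal polyhedron in hyperbolic three-space has a limit set on the sphere at infinity, just as an infinite Kleinian group does. For groups, the basic fact about the size of this set is the Ahlfors measure conjecture \cite{Ahl64,Ahl66}: the limit set of a finitely generated Kleinian group has zero area or is the whole sphere. The conjecture stood for forty years. It was settled by the tameness theorem of Agol \cite{Agol} and Calegari--Gabai \cite{CG06}, together with the work of Thurston, Bonahon and Canary \cite{Bon86,Can93,Thu}.

Ge--Lu--Wang--Zhou \cite{GLWZ1} recently began the study of random ideal polyhedra in which the symmetry group is replaced by unimodularity. They treat one-ended polyhedra in their uniformized position, where the limit set is a point or a round circle, and they propose the multi-ended case for further study. Beyond their class the limit set can be a fractal, and every difficulty caused by degenerate surface groups is present. There is also no quotient manifold to which the tameness theorem could be applied.

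In this paper we prove the Ahlfors measure theorem in the unimodular setting, with finite generation replaced by finite mean degree. The proof is analytic and does not use the known result for groups, so it gives a new proof of that result as well.

\subsection{Random ideal polyhedra and their limit sets}
We use the ball model of $\HH$, with distance $d$ and boundary sphere $\Sp$.

\begin{introdefinition}[ideal polyhedron]
An \emph{infinite ideal polyhedron} is a closed convex set $P\subset\HH$ with nonempty interior, cut out by the half-spaces supporting an infinite family of faces with the following properties. Each face is an ideal polygon with finitely many sides, each side lies in two faces, each compact set meets finitely many faces, and the face-adjacency graph is connected. The \emph{limit set} $\Lambda(P)\subset\Sp$ is the set of accumulation points of the vertices of these faces.
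\end{introdefinition}

A random polyhedron with a root face $f_\rho$ is \emph{unimodular} if the mass transport principle holds for all isometry-invariant transports between its faces. Unimodular random circle packings in $\Sp$ are defined in the same way, with M\"obius-invariant transports between disks. We write $\deg(f)$ for the number of sides of $f$.

\begin{theorem}[Zero area]\label{thm:poly}
\leavevmode
\begin{enumerate}
\item Let $(P,f_\rho)$ be a unimodular random infinite ideal polyhedron with $\E[\deg(f_\rho)]<\infty$. Then $\Lambda(P)$ has zero area almost surely.
\item Consider a unimodular random circle packing whose tangency graph is connected, has minimum degree at least three and has finite mean degree. Then the set of points at which the disks accumulate has zero area almost surely.
\end{enumerate}
\end{theorem}

For a single polyhedron the conclusion can fail. A sufficiently fine net for the Poincar\'e metric of a Jordan domain is the vertex set of an ideal polyhedron whose limit set is the boundary curve, and this curve may have positive area. The same construction gives unimodular examples when the net is periodic and lies in the invariant domain of a quasi-Fuchsian or singly degenerate closed surface group. Schottky groups give examples with infinitely many ends, and the maps of Theorem~\ref{thm:conf} below give examples with no symmetries.

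\subsection{Unimodular configurations and the measure dichotomy}
Planarity and convexity play no part in the proof, and our main theorem concerns arbitrary graphs.

\begin{introdefinition}[configuration]
A \emph{configuration} $(G,x)$ consists of a connected, locally finite simple graph $G=(V,E)$ and a map $v\mapsto x_v$ from $V$ to $\HH$ which is \emph{proper}: each bounded set contains $x_v$ for only finitely many $v$. A random rooted configuration $(G,x,\rho)$ is \emph{unimodular} if
\begin{equation}\label{eq:mtp}
\E\sum_{v\in V}F(G,x,\rho,v)=\E\sum_{v\in V}F(G,x,v,\rho)
\end{equation}
for every Borel function $F\ge0$ that is unchanged by relabeling the vertices and by composing $x$ with an isometry of $\HH$.
\end{introdefinition}

Nothing is assumed about the distances between neighbors. The \emph{limit set} $\Lambda\subset\Sp$ is the set of accumulation points of $(x_v)_{v\in V}$. The \emph{conical limit set} $\Lambda_c\subset\Lambda$ consists of the endpoints of the geodesic rays that pass within a bounded distance of infinitely many $x_v$. The \emph{Poincar\'e series} is
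\[
Z(v):=\sum_{w\in V}e^{-2d(x_v,x_w)}.
\]
Whether it converges does not depend on $v$.

\begin{theorem}[Measure dichotomy]\label{thm:main}
Let $(G,x,\rho)$ be a unimodular random configuration with $\E[\deg(\rho)]<\infty$. Then almost surely one of the following holds:
\begin{enumerate}
\item $Z(\rho)<\infty$, and $\Lambda$ has zero area;
\item $Z(\rho)=\infty$, and $\Lambda_c$ has full area, so that $\Lambda=\Sp$.
\end{enumerate}
\end{theorem}

The order of the moment cannot be lowered.

\begin{proposition}[Sharpness]\label{prop:sharp}
There is a unimodular random configuration with $\E[\deg(\rho)^p]<\infty$ for all $0<p<1$ whose limit set has positive area and is not $\Sp$.
\end{proposition}

\subsection{Kleinian groups, percolation and conformal maps}
Let $\Gamma$ be a discrete group of isometries of $\HH$. We place each $\gamma\in\Gamma$ at the point $x_\gamma=\gamma(0)$.

\begin{theorem}[Invariant percolation]\label{thm:perc}
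Let $\omega$ be a $\Gamma$-invariant random graph with vertex set $\Gamma$ and finite mean degree. Then almost surely every component of $\omega$ satisfies the dichotomy of Theorem~\ref{thm:main}. In particular, its limit set has zero area or equals $\Sp$.
\end{theorem}

When $\omega$ is a Cayley graph, this is the Ahlfors measure conjecture, together with the divergence of the Poincar\'e series when $\Lambda=\Sp$. In that case only the proof is new. The theorem extends these statements to every Kleinian group of finite cost in the sense of \cite{Gab00}. It also covers the clusters of an arbitrary invariant percolation on a Cayley graph of a lattice, including Bernoulli percolation at every parameter and the uniform and minimal spanning forests.

The next result is the random counterpart of the Ahlfors conjecture for the closure of a Bers slice. It requires no quasiconformal extension.

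\begin{theorem}[Invariant conformal maps]\label{thm:conf}
Let $\varphi:\D\to\C$ be a random univalent holomorphic function. Suppose that the law of its Schwarzian derivative, regarded as a quadratic differential, is invariant under a cocompact Fuchsian group. Then $\partial\varphi(\D)$ has zero area almost surely.
\end{theorem}

\subsection{The Dirichlet space and a trace inequality}
The main work lies in the convergent case of Theorem~\ref{thm:main}. Let $\cH$ be the Dirichlet space of the sphere, on which the isometries of $\HH$ act orthogonally. Each edge of $G$ gives a vector in $\cH$, the difference of the Busemann functions of its endpoints. Let $\Pi$ be the projection onto the closed span of these vectors. We compare two estimates for $\Pi$.

First, $\Pi$ is large if $\Lambda$ has positive area. A function orthogonal to all edge vectors has a harmonic extension that is constant on the points $x_v$, and we show that its gradient then vanishes almost everywhere on $\Lambda$. Hence $\tr(\Pi B)$ is at least twice the visual measure of $\Lambda$ from $x_\rho$, where $B$ is a natural positive operator attached to the sphere of radius $R$ about $x_\rho$.

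Second, $\Pi$ is small, because its range is spanned by $\frac12\E[\deg(\rho)]$ vectors per vertex. We prove a unimodular version of the matrix inequality
\[
\tr(\Pi B)\le(\operatorname{rank}\Pi)^{1/2}(\tr B^2)^{1/2}.
\]
The squared matrix coefficients that occur are $O(e^{-2d})$, which is also the decay of the Green function of $\HH$. The last factor is therefore controlled by the tail of the Poincar\'e series, and it tends to zero as $R\to\infty$.

\subsection{Background and related work}
Ahlfors \cite{Ahl66} proved his conjecture for geometrically finite groups. Thurston \cite{Thu} treated geometrically tame manifolds, Bonahon \cite{Bon86} freely indecomposable groups, Canary \cite{Can93} topologically tame manifolds, and Brock--Bromberg--Evans--Souto \cite{BBES} algebraic limits of geometrically finite groups. The general case followed from \cite{Agol,CG06}. To our knowledge, every previous proof in the geometrically infinite case uses surfaces of bounded area that exit the ends of the quotient manifold. The analogous statement for Julia sets is false \cite{BC12}.

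Finite ideal polyhedra were characterized by Rivin \cite{Riv96}, and the existence and rigidity of infinite ones are studied in \cite{GYZ}. The theory of unimodular random polyhedra \cite{GLWZ1,GLWZ2} builds on Aldous--Lyons \cite{AL07} and Angel--Hutchcroft--Nachmias--Ray \cite{AHNR16,AHNR18}. Our configurations are a three-dimensional version of the unimodular embeddings of Benjamini--Tim\'ar \cite{BT}. Limit sets of invariant percolations and forests in the hyperbolic plane are studied in \cite{BLS15,BS01}, and those of Bernoulli clusters in higher dimensions in \cite{Cza}.

Several of our tools have known ancestors. The trace on equivariant operators is that of \cite[Section~5]{AL07}. Lemma~\ref{lem:dim} is the dimension count behind Gaboriau's inequality between cost and the first $\ell^2$-Betti number \cite{Gab02}, and Lemma~\ref{lem:cut} is close to his lower bound for the cost of a free product \cite{Gab00}. The matrix inequality above is the one behind the Welch bound \cite{Wel74}. Cocycles of hyperbolic isometry groups with values in Hilbert spaces on the boundary are classical; see \cite{CCJJV}. Section~\ref{sec:unique} uses the standard capacity estimate for continua, and the divergent case adapts the Hopf--Tsuji--Sullivan argument \cite{Sul81}. Bogachev \cite{Bog} recently used von Neumann dimension for a different problem on the sphere at infinity, the singularity of hitting measures.

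\medskip
\noindent\textbf{Organization of the paper.}
Section~2 introduces equivariant operators and the Dirichlet space. Section~3 proves the dimension inequalities, and Section~4 proves a uniqueness theorem for Sobolev functions on the limit set. Section~5 contains the proofs of Theorem~\ref{thm:main} and Proposition~\ref{prop:sharp}. Section~6 derives the applications, and Section~7 lists some open questions.

\section{Preliminaries}

All Hilbert spaces are real and separable. The letter $C$ denotes an absolute constant, which may change from line to line.

\subsection{Mass transport and equivariant operators}\label{sec:mtp}
We use two standard consequences of \eqref{eq:mtp}. First, an invariant property that holds almost surely at the root holds almost surely at every vertex: send unit mass to each vertex where it fails. Second, unimodularity is preserved if new points are drawn independently from equivariantly assigned laws: average the transport over the new randomness.

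We will consider Hilbert spaces $K=\bigoplus_{v\in V}K_v$, where $K_v$ is either the Dirichlet space defined below or $\ell^2$ of a countable set attached to $v$. A relabeling of the vertices and an isometry of $\HH$ induce an orthogonal map between the corresponding spaces. A family of vectors or operators is \emph{equivariant} if it depends measurably on $(G,x)$ and is respected by these maps. Adjoints, polar decompositions and projections onto closed spans of countably many vectors preserve equivariance. Their measurability follows from the Gram--Schmidt process and functional calculus.

For a bounded equivariant operator $T:K\to K'$, put
\[
\|T\|_\tau^2:=\E\sum_i\|Tc_i\|^2\in[0,\infty],
\]
where $(c_i)$ is an orthonormal basis of $K_\rho$. Send from $u$ to $v$ the squared Hilbert--Schmidt norm of the block $K_u\to K'_v$ of $T$. Then \eqref{eq:mtp} gives
\begin{equation}\label{eq:trace}
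\|T\|_\tau=\|T^*\|_\tau .
\end{equation}

\subsection{The Dirichlet space and Busemann functions}
Let $\sigma$ be the normalized area measure on $\Sp$. The \emph{Dirichlet space} $\cH$ is $W^{1,2}(\Sp)$ modulo constants, with inner product
\[
\ip{f}{f'}=\int_\Sp\nabla f\cdot\nabla f'\,d\sigma .
\]
The measure $|\nabla f|^2\,d\sigma$ is conformally invariant in dimension two. Hence each isometry $\gamma$ of $\HH$ acts orthogonally on $\cH$ by $f\mapsto f\circ\gamma^{-1}$.

For $y\in\HH$ and $\xi\in\Sp$, set
\[
p_y(\xi)=\frac{1-|y|^2}{|y-\xi|^2},\qquad b_y=\log p_y,\qquad \sigma_y=p_y^2\,\sigma,\qquad \widehat f(y)=\int_\Sp f\,d\sigma_y .
\]
Thus $\sigma_y$ is the visual probability measure at $y$, the function $\widehat f$ is the hyperbolic harmonic extension of $f$, and $b_0=0$. Since $p_{\gamma y}(\gamma\xi)|\gamma'(\xi)|=p_y(\xi)$, the isometry $\gamma$ carries $b_y-b_z$ to $b_{\gamma y}-b_{\gamma z}$.

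The map $y\mapsto b_y$ from $\HH$ to $\cH$ is smooth. Let $D_y:T_y\HH\to\cH$ be its derivative, and put
\[
A_y:=D_yD_y^*,\qquad \psi(t):=t\coth t-1 .
\]
Then $A_y$ is a positive operator on $\cH$, equivariant in $y$. Note that $t-1\le\psi(t)\le t$.

\begin{lemma}\label{lem:bus}
Let $y,z\in\HH$ and $f\in W^{1,2}(\Sp)$. Then:
\begin{enumerate}
\item $\widehat f(y)-\widehat f(z)=\ip{f}{b_y-b_z}$;
\item $\|b_y-b_z\|^2=2\psi(d(y,z))$;
\item $\tr(A_yA_z)\le Ce^{-2d(y,z)}$;
\item $\sum_i|\nabla(D_ya_i)|^2\,\sigma=2\sigma_y$ for every orthonormal basis $(a_i)$ of $T_y\HH$.
\end{enumerate}
\end{lemma}

\begin{proof}
The round metric multiplied by $p_y^2$ is a M\"obius pullback of the round metric, so it has curvature one. This says that $-\Delta b_y=p_y^2-1$. Integration by parts gives $\ip f{b_y}=\widehat f(y)-\widehat f(0)$, and (1) follows.

For (2) we may take $z=0$. Put $t=d(0,y)$. We have $1/p_y(\xi)=\cosh t-s\sinh t$, where $s$ is the cosine of the angle between $y$ and $\xi$. Under $\sigma$ the variable $s$ is uniform on $[-1,1]$, so
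\[
\widehat{b_y}(0)=-\frac12\int_{-1}^1\log(\cosh t-s\sinh t)\,ds=-\psi(t).
\]
An isometry exchanging $0$ and $y$ shows that $\widehat{b_y}(y)=\psi(t)$. Now apply (1) to $f=b_y$.

For (3), differentiate (2) once in each variable:
\[
\ip{D_ya}{D_za'}=-\partial_a\partial_{a'}\,\psi(d(y,z)).
\]
Suppose $t=d(y,z)>0$. Choose orthonormal frames $(a_i)$ at $y$ and $(a_i')$ at $z$ that are parallel along the geodesic from $y$ to $z$, with first vector tangent to it. In the hyperboloid model $\cosh d$ is bilinear. Differentiating it shows that $\partial_{a_1}d=-1$, $\partial_{a_1'}d=1$ and $\partial_{a_i}\partial_{a_i'}d=-1/\sinh t$ for $i=2,3$, and that the other first and mixed derivatives vanish. The matrix of $D_y^*D_z$ is therefore
\[
\operatorname{diag}\Bigl(\psi''(t),\ \frac{\psi'(t)}{\sinh t},\ \frac{\psi'(t)}{\sinh t}\Bigr),
\qquad
\psi'(t)=\coth t-\frac t{\sinh^2t},\quad \psi''(t)=\frac{2\psi(t)}{\sinh^2t}.
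\]
The diagonal entries tend to $2/3$ as $t\to0$ and are $O(e^{-t})$ as $t\to\infty$. Since $\tr(A_yA_z)$ is the sum of their squares, (3) follows.

By conformal invariance it suffices to check (4) at $y=0$. There the $D_0a_i$ are the three coordinate functions on $\Sp$, whose squared gradients add up to $2$.
\end{proof}

\subsection{Spherical averages}
Let $g(t)=\coth t-1$. The Green function of $\HH$ is $g(d(y,z))/4\pi$. We have $g(t)\ge2e^{-2t}$ for all $t>0$, and $g(t)\le3e^{-2t}$ for $t\ge1$. For $R\ge1$, let $B_{y,R}$ be the average of $A_{y'}$ over the sphere $\{y':d(y,y')=R\}$. It is a positive trace class operator.

\begin{lemma}\label{lem:avg}
Let $y,z,z'\in\HH$ and $R\ge1$. Then:
\begin{enumerate}
\item $\tr(B_{y,R}B_{z,R})\le Ce^{-2\max\{R,\,d(y,z)\}}$;
\item $\ip{B_{y,R}(b_z-b_{z'})}{b_z-b_{z'}}\le C\ell^2e^{2\ell}\,e^{-2d(y,z)}$, where $\ell=d(z,z')$.
\end{enumerate}
\end{lemma}

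\begin{proof}
By Newton's theorem, the average of $g(d(y',z))$ over the sphere of radius $R$ about $y$ is $g(\max\{R,d(y,z)\})$. Lemma~\ref{lem:bus}(3) therefore gives
\begin{equation}\label{eq:BA}
\tr(B_{y,R}A_z)\le C\,g(\max\{R,d(y,z)\}).
\end{equation}
As a function of $z$, the right side is the minimum of a constant and a multiple of the Green function. It is thus superharmonic, and its average over a sphere is at most its value at the center. This proves (1).

For a unit vector $a\in T_w\HH$ we have $\|B_{y,R}^{1/2}D_wa\|^2\le\tr(B_{y,R}A_w)$, which is at most $Ce^{-2d(y,w)}$ by \eqref{eq:BA}. Integrating along the geodesic from $z'$ to $z$ gives (2).
\end{proof}

\section{Dimension inequalities}

In this section $(G,x,\rho)$ is a unimodular random configuration, and
\[
m:=\tfrac12\,\E[\deg(\rho)]<\infty .
\]
Let $\vec E$ be the set of oriented edges. An edge $e\in\vec E$ has tail $e^-$, head $e^+$ and reversal $\bar e$.

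\subsection{The span of the edge vectors}

\begin{lemma}\label{lem:dim}
Let $(h_e)_{e\in\vec E}$ be an equivariant family of vectors in $K=\bigoplus_vK_v$ with $h_{\bar e}=-h_e$. Let $Q$ be the projection onto their closed span. Then $\|Q\|_\tau^2\le m$.
\end{lemma}

\begin{proof}
After normalizing the nonzero vectors, we may assume $\|h_e\|\le1$. Write $h_e(v)$ for the component of $h_e$ in $K_v$, and send mass $\sum_{e^-=u}\|h_e(v)\|^2$ from $u$ to $v$. The root sends at most $\deg(\rho)$. Hence, almost surely, $\sum_e\|h_e(v)\|^2<\infty$ for every $v$.

Define $Tc=(\ip c{h_e})_{e\in\vec E}$ on the set of $c\in K$ for which this sequence lies in
\[
\ell^2(\vec E)=\bigoplus_v\ell^2(\{e:e^-=v\}).
\]
The operator $T$ is closed. It is densely defined, since its domain contains every $K_v$. Its kernel is the kernel of $Q$. So the partial isometry $J$ in the polar decomposition of $T$ satisfies $J^*J=Q$. The range of $J$ consists of antisymmetric functions, which gives $\|J^*\delta_e\|^2\le\frac12$ for each $e$. By \eqref{eq:trace},
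\[
\|Q\|_\tau^2=\|J\|_\tau^2=\|J^*\|_\tau^2=\E\sum_{e^-=\rho}\|J^*\delta_e\|^2\le m. \qedhere
\]
\end{proof}

\subsection{The trace inequality}
For $e\in\vec E$, put
\[
\beta_e:=b_{x_{e^+}}-b_{x_{e^-}}\in\cH .
\]
Let $\cL$ be the linear span of these vectors, and let $\Pi$ be the projection of $\cH$ onto the closure of $\cL$.

\begin{theorem}[Trace inequality]\label{thm:trace}
Let $(B_v)_{v\in V}$ be an equivariant family of positive trace class operators on $\cH$. Suppose that $I:=\E\sum_v\tr(B_\rho B_v)$ is finite, and that almost surely $\sum_v\ip{B_v\beta_e}{\beta_e}<\infty$ for every $e\in\vec E$. Then
\[
\E\,\tr(\Pi B_\rho)\le\sqrt{m\,I}.
\]
\end{theorem}

\begin{proof}
Let $K=\bigoplus_v\cH$. Define $Uf=(B_v^{1/2}f)_{v\in V}$ on the domain
\[
\cH_U=\Bigl\{f\in\cH:\sum_v\ip{B_vf}f<\infty\Bigr\},
\]
which contains $\cL$. The operator $U$ is closed but may be unbounded. To handle this, fix $\eps>0$ and give $\cH_U$ the inner product
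\[
\ip f{f'}_\eps=\ip f{f'}+\eps\ip{Uf}{Uf'}.
\]
Then $\cH_U$ is a Hilbert space and $U:\cH_U\to K$ is bounded. Let $U_\eps^*$ be its adjoint, and let $\Pi_\eps$ be the projection of $\cH_U$ onto the closure of $\cL$, both for this inner product. The operators
\[
M=UU_\eps^*,\qquad M'=U\Pi_\eps U_\eps^*
\]
on $K$ are bounded and equivariant, and $0\le M'\le M$.

Let $(f_i)$ be an orthonormal basis of $\cH$. Let $c_i\in K_\rho$ be the copy of $f_i$ at the root, and put $s_i=B_\rho^{1/2}f_i$ and $t_i=U_\eps^*c_i$. Then
\begin{equation}\label{eq:adj}
\ip{t_i}f_\eps=\ip{c_i}{Uf}=\ip{s_i}f\qquad(f\in\cH_U).
\end{equation}

\smallskip\noindent\emph{Step 1: a bound for $M$.}
We have $\sum_i\sum_v\|B_v^{1/2}s_i\|^2=\sum_v\tr(B_\rho B_v)$, so almost surely all $s_i$ lie in $\cH_U$. Taking $f=t_i-s_i$ in \eqref{eq:adj} gives
\[
\|t_i-s_i\|^2+\eps\ip{Ut_i}{Ut_i-Us_i}=0 .
\]
Hence $\|Mc_i\|=\|Ut_i\|\le\|Us_i\|$, and therefore $\|M\|_\tau^2\le I$.

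\smallskip\noindent\emph{Step 2: a bound for $M'$.}
Let $Q$ be the projection of $K$ onto the closed span of the vectors $U\beta_e$. By Lemma~\ref{lem:dim}, $\|Q\|_\tau^2\le m$. The operator $M'$ is self-adjoint and its range lies in that of $Q$, so $M'=QM'Q\le QMQ$. By \eqref{eq:trace}, $\|MQ\|_\tau=\|QM\|_\tau\le\|M\|_\tau$. The Cauchy--Schwarz inequality now gives
\begin{equation}\label{eq:Mprime}
\E\sum_i\ip{M'c_i}{c_i}\le\E\sum_i\ip{MQc_i}{Qc_i}\le\|MQ\|_\tau\|Q\|_\tau\le\sqrt{mI}.
\end{equation}

\smallskip\noindent\emph{Step 3: the limit $\eps\downarrow0$.}
By \eqref{eq:adj} and the variational formula for a projection,
\[
\ip{M'c_i}{c_i}=\|\Pi_\eps t_i\|_\eps^2=\sup_{f\in\cL}\bigl(2\ip{s_i}f-\|f\|^2-\eps\|Uf\|^2\bigr).
\]
As $\eps\downarrow0$, this increases to $\sup_{f\in\cL}(2\ip{s_i}f-\|f\|^2)=\|\Pi s_i\|^2$. Since $\sum_i\|\Pi s_i\|^2=\tr(\Pi B_\rho)$, the theorem follows from \eqref{eq:Mprime} by monotone convergence.
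\end{proof}

\subsection{The complement of a Voronoi cell}
The edges of $G$ may be very long, so the connectedness of $G$ has no immediate geometric meaning. The next lemma turns it into a connectedness property on the sphere.

Suppose that $x$ is injective. For distinct $v,w\in V$, put
\[
O_{v,w}=\{\xi\in\Sp:p_{x_w}(\xi)>p_{x_v}(\xi)\},\qquad O_v=\bigcup_{w\ne v}O_{v,w}.
\]
Thus $O_{v,w}$ is the open spherical cap at infinity of the half-space of points closer to $x_w$ than to $x_v$.

\begin{lemma}\label{lem:cut}
If $x$ is almost surely injective, then almost surely each $O_v$ has finitely many connected components.
\end{lemma}

\begin{proof}
Let $\Vor(v)$ be the closed Voronoi cell of $x_v$. Define a graph $\cD$ on $V$ by joining two distinct vertices when their cells meet. Since $x$ is proper, the cells form a locally finite closed cover of $\HH$. So $\cD$ is connected, although it need not be locally finite. Let $N(v)$ be the number of components of $\cD-v$.

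Suppose that $u,w\ne v$ are adjacent in $\cD$, and take $y\in\Vor(u)\cap\Vor(w)$. The geodesic ray from $x_v$ through $y$ starts off the bisector of $x_v$ and $x_u$, and meets it no later than at $y$. It therefore crosses this plane transversally and ends in $O_{v,u}$. For the same reason it ends in $O_{v,w}$, so the two caps intersect. It follows that $O_v$ has at most $N(v)$ components. We show that $\E[N(\rho)]\le2m$.

Let $K_v$ be $\ell^2$ of the set of components of $\cD-v$. For $w\ne v$, let $k_w(v)\in K_v$ be the basis vector of the component containing $w$, and put $k_w(w)=0$. Then $k_u(v)=k_w(v)$ for every $v$ outside any given path from $u$ to $w$ in $\cD$. So $k_u-k_w$ has finite support and belongs to $K=\bigoplus_vK_v$.

Apply Lemma~\ref{lem:dim} to $h_e=k_{e^+}-k_{e^-}$. As $G$ is connected, the range of $Q$ contains all the differences $k_u-k_w$. Each component of $\cD-\rho$ contains a $\cD$-neighbor $w$ of $\rho$. The vector $k_w-k_\rho$ is supported on $\{w,\rho\}$ and has squared norm $2$. Its inner product with the basis vector $c\in K_\rho$ of that component is $1$. Hence $\|Qc\|^2\ge\frac12$, and $\frac12\E[N(\rho)]\le\|Q\|_\tau^2\le m$.
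\end{proof}

\section{Uniqueness on the limit set}\label{sec:unique}

This section is deterministic. Distances and diameters on $\Sp$ are Euclidean.

\begin{theorem}[Uniqueness]\label{thm:unique}
Let $x:V\to\HH$ be injective and proper, and suppose that each $O_v$ has finitely many components. If $f\in W^{1,2}(\Sp)$ and $\widehat f(x_v)=0$ for all $v\in V$, then $f=0$ almost everywhere on $\Lambda$.
\end{theorem}

\subsection{An energy estimate}
For $y\ne0$ put $r_y=\sqrt{1-|y|^2}$ and
\[
O(y)=\{\xi:p_y(\xi)>1\}=\{\xi\in\Sp:|\xi-y|<r_y\}.
\]
This cap has diameter $2r_y$. If $x_v=0$, then $O_{v,w}=O(x_w)$.

\begin{lemma}\label{lem:cap}
Suppose that $W=O(y_1)\cup\dots\cup O(y_n)$ is connected and has diameter $r\le\frac12$. Then some convex combination $\beta$ of $b_{y_1},\dots,b_{y_n}$ satisfies $\|\beta\|^2\le C\log(1/r)$.
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{eq:log}
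\ip{b_y}{b_z}\le C+4\log\frac1{|\eta-\zeta|}\qquad\text{for }\eta\in O(y),\ \zeta\in O(z).
\end{equation}
Put $q=d(0,y)+d(0,z)-d(y,z)$. Lemma~\ref{lem:bus}(2) and polarization give
\[
\ip{b_y}{b_z}=\psi(d(0,y))+\psi(d(0,z))-\psi(d(y,z))\le q+1 .
\]
We have $e^{d(0,y)}\le4/r_y^2$ and $e^{d(y,z)}\ge\cosh d(y,z)\ge2|y-z|^2/(r_yr_z)^2$. Together with $q\le2\min\{d(0,y),d(0,z)\}$, these give
\[
e^q\le\min\Bigl\{\frac{16}{r_y^4},\ \frac{16}{r_z^4},\ \frac8{|y-z|^2}\Bigr\}\le\frac{32}{\max\{r_y,r_z,|y-z|\}^4}.
\]
Since $|\eta-\zeta|\le r_y+|y-z|+r_z$, we obtain \eqref{eq:log}.

Choose $\eta_0\in W$ at distance more than $r/2$ from some other point of $W$. As $W$ is connected, for each $s\in(0,r/2)$ there is a first index $j(s)$ such that $O(y_{j(s)})$ contains a point at distance $s$ from $\eta_0$. The points obtained for $s$ and $s'$ are at least $|s-s'|$ apart. Let $\beta$ be the average of $b_{y_{j(s)}}$ over $s\in(0,r/2)$. By \eqref{eq:log},
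\[
\|\beta\|^2\le\frac4{r^2}\int_0^{r/2}\!\!\int_0^{r/2}\Bigl(C+4\log\frac1{|s-s'|}\Bigr)ds\,ds'\le C\log\frac1r . \qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{thm:unique}}
Discard from $\Lambda$ the countably many circles $\{p_{x_u}=p_{x_w}\}$ with $u\ne w$. For a remaining point $\xi$, let $v(\xi)$ be the vertex maximizing $w\mapsto p_{x_w}(\xi)$. If there is no maximizer, let $v(\xi)$ be a fixed vertex. As $V$ is countable, it suffices to fix $v$ and treat almost every $\xi$ with $v(\xi)=v$. The problem is M\"obius invariant, so we assume $x_v=0$. We may also assume that $\xi$ is a Lebesgue point of both $f$ and $|\nabla f|^2$.

\smallskip\noindent\emph{Step 1: small connected sets near $\xi$.}
We claim that there are connected finite unions $W$ of caps $O(x_w)$, $w\neq v$, with $r=\diam W$ arbitrarily small and $\dist(\xi,W)\le r$. Note that, by properness, only finitely many caps have diameter above any given positive number.

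If there is no maximizer, then $p_{x_w}(\xi)>1$ for infinitely many $w$. So $\xi$ lies in infinitely many caps, and we take $W$ to be one of them.

If $v$ is the maximizer, then $\xi$ has positive distance from each cap. Since $\xi\in\Lambda$, it lies in the closure of $O_v$, and hence in the closure of one of the finitely many components of $O_v$. This component is open and connected. For small $\delta$ it therefore contains a path crossing the annulus $\{\delta\le|\eta-\xi|\le2\delta\}$ and lying within it. Cover the path by finitely many caps that meet it, and let $W$ be their union. Then $W$ is connected and $\dist(\xi,W)\le\delta\le\diam W$. Any fixed cap misses the annulus once $\delta$ is small, so $\diam W\to0$ as $\delta\to0$. This proves the claim.

\smallskip\noindent\emph{Step 2: localization.}
Take such a set $W$, with $r$ small. In this step the implied constants may depend on $f$ and $\xi$. Let $X=\{\eta\in\Sp:|\eta-\xi|<2\sqrt r\}$, and let $a$ be the mean of $f$ on $X$. Choose a cutoff $0\le\chi\le1$ supported in $X$, equal to $1$ within distance $\sqrt r$ of $\xi$, and with $|\nabla\chi|\le C/\sqrt r$. Write
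\[
f=a+f_1+f_2,\qquad f_1=\chi(f-a),\qquad f_2=(1-\chi)(f-a).
\]
The Poincar\'e inequality on $X$ and the choice of $\xi$ give
\[
\|f_1\|^2+\int_\Sp f_1^2\,d\sigma\le C\int_X|\nabla f|^2\,d\sigma=O(r).
\]
In particular $\widehat{f_1}(0)=O(\sqrt r)$.

Let $O(y)$, with $y=x_w$, be one of the caps forming $W$. Then $r_y\le r/2$ and $|y-\xi|\le3r$. On the support of $f_2$ we thus have $|y-\eta|\ge\sqrt r/2$, and so $p_y\le r$. Hence $\widehat{f_2}(y)=O(r^2)$. By Lemma~\ref{lem:bus}(1),
\[
0=\widehat f(y)=a+\widehat{f_1}(0)+\ip{f_1}{b_y}+\widehat{f_2}(y)=a+\ip{f_1}{b_y}+O(\sqrt r),
\]
uniformly over these caps. Averaging with the weights of Lemma~\ref{lem:cap} gives
\[
|a|\le\|f_1\|\,\|\beta\|+O(\sqrt r)=O\bigl(\sqrt{r\log(1/r)}\bigr).
\]
As $r\to0$ we have $a\to f(\xi)$. Therefore $f(\xi)=0$. \qed

\section{Dichotomy theorem}

\subsection{Proof of Theorem \ref{thm:main}: the convergent case}
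Replace each $x_v$ by an independent uniform point of the unit ball about it. This preserves unimodularity, properness, the limit set and the finiteness of $Z$. We may thus assume that $x$ is injective.

Let $f\in\cH$ satisfy $\Pi f=0$. By Lemma~\ref{lem:bus}(1) and the connectedness of $G$, the value $\widehat f(x_v)$ does not depend on $v$. Subtracting a constant, we may take it to be zero. By Lemma~\ref{lem:cut} and Theorem~\ref{thm:unique}, $f=0$ almost everywhere on $\Lambda$. The gradient of a Sobolev function vanishes almost everywhere on a level set. Hence, almost surely,
\[
\nabla(\Pi f)=\nabla f\quad\text{a.e.\ on }\Lambda,\qquad\text{for every }f\in\cH .
\]
Together with Lemma~\ref{lem:bus}(4), this gives, for every $y\in\HH$,
\[
\tr(\Pi A_y)=\sum_{i=1}^3\|\Pi D_ya_i\|^2\ge\sum_{i=1}^3\int_\Lambda|\nabla(D_ya_i)|^2\,d\sigma=2\sigma_y(\Lambda).
\]
The function $y\mapsto\sigma_y(\Lambda)$ is harmonic, so averaging over a sphere yields
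\begin{equation}\label{eq:lower}
\tr(\Pi B_{x_\rho,R})\ge2\sigma_{x_\rho}(\Lambda)\qquad\text{for all }R\ge1 .
\end{equation}

Fix $\lambda<\infty$ and put $B_v=\mathbf 1_{\{Z(v)\le\lambda\}}B_{x_v,R}$. If $Z(\rho)=\infty$, all $B_v$ vanish. Otherwise Lemma~\ref{lem:avg}(2) bounds $\sum_v\ip{B_v\beta_e}{\beta_e}$ by a finite multiple of $Z(e^+)$. By Lemma~\ref{lem:avg}(1),
\[
I=\E\sum_v\tr(B_\rho B_v)\le C\,\E\Bigl[\mathbf 1_{\{Z(\rho)\le\lambda\}}\sum_ve^{-2\max\{R,\,d(x_\rho,x_v)\}}\Bigr]\le C\lambda .
\]
So Theorem~\ref{thm:trace} applies, and with \eqref{eq:lower} it gives
\[
\E\bigl[\mathbf 1_{\{Z(\rho)\le\lambda\}}\,\sigma_{x_\rho}(\Lambda)\bigr]^2
\le C\,m\,\E\Bigl[\mathbf 1_{\{Z(\rho)\le\lambda\}}\sum_ve^{-2\max\{R,\,d(x_\rho,x_v)\}}\Bigr].
\]
The left side does not depend on $R$. The right side tends to zero as $R\to\infty$, by dominated convergence. Since $\lambda$ is arbitrary and $\sigma_{x_\rho}$ is equivalent to $\sigma$, we conclude that $\sigma(\Lambda)=0$ almost surely on the event $\{Z(\rho)<\infty\}$. \qed

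\subsection{Proof of Theorem \ref{thm:main}: the divergent case}
Let $Y_v$ be the closed unit ball about $x_v$, and let $Y=\bigcup_vY_v$. Let $u(y)$ be the probability that hyperbolic Brownian motion started at $y$ hits the closed set $Y$. The function $u$ is superharmonic, equals $1$ on $Y$ and is harmonic off $Y$. Its Riesz measure $\mu=-\Delta u$ is supported on $Y$, and the Riesz decomposition gives
\[
\frac1{4\pi}\int g(d(y,z))\,d\mu(z)\le u(y)\le1 .
\]
Let $n(z)$ be the number of balls $Y_v$ containing $z$, and put $\mu_v=\int_{Y_v}n^{-1}\,d\mu$. Since $g(t)\ge2e^{-2t}$, we get $\sum_v\mu_ve^{-2d(x_\rho,x_v)}\le C$. By \eqref{eq:mtp},
\[
\E[\mu_\rho Z(\rho)]=\E\sum_v\mu_ve^{-2d(x_\rho,x_v)}\le C .
\]
Hence, almost surely on $\{Z(\rho)=\infty\}$, all $\mu_v$ vanish. Then $u$ is harmonic, and $u\equiv1$ by the maximum principle.

Suppose that on this event $\sigma(\Lambda_c)<1$. The ray from $0$ to a point outside $\Lambda_c$ meets only finitely many $Y_v$. So there are a finite set $V_0\subset V$ and a set $X\subset\Sp$ of positive area such that the rays from $0$ to $X$ miss $Y_v$ for every $v\notin V_0$. Consider the harmonic function $h(y)=\sigma_y(\Sp\setminus X)$. By Fatou's theorem, $\inf h=0$.

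Let $v\notin V_0$. If the angle at $x_v$ between $0$ and $\xi\in\Sp$ is at least $\pi/2$, then the ray from $0$ to $\xi$ passes within distance $\operatorname{arcosh}\sqrt2<1$ of $x_v$, so $\xi\notin X$. Thus $h(x_v)\ge\frac12$. As $V$ is infinite, such vertices exist, and $h$ is positive everywhere. Harnack's inequality and the finiteness of $V_0$ give $c:=\inf_Yh>0$. Optional stopping then gives $u\le h/c$, which contradicts $u\equiv1$. Hence $\sigma(\Lambda_c)=1$, and the closed set $\Lambda$ equals $\Sp$. \qed

\subsection{Proof of Proposition \ref{prop:sharp}}
We start from a classical type of infinitely generated group. Take a compact nowhere dense set $X\subset\Sp$ of positive area. Choose small, pairwise disjoint closed disks outside $X$ that accumulate exactly on $X$ and avoid some open set. The reflections $s_1,s_2,\dots$ in their boundary circles generate a discrete group $\Gamma$. Its limit set contains $X$ and is not $\Sp$. The element $a=s_1s_2$ has infinite order.

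For $n\ge3$, let $M_n\subset\Gamma$ contain each element independently with probability $2^{-n}$. Let $\pi_n(\gamma)$ be the first element of $M_n$ in the sequence $\gamma,\gamma a,\gamma a^2,\dots$. For all $\gamma\in\Gamma$ and $n\ge3$, join
\[
\gamma\text{ to }\gamma a,\qquad \gamma\text{ to }\gamma s_1,\qquad \pi_n(\gamma)\text{ to }\pi_n(\gamma s_n).
\]
This random graph is $\Gamma$-invariant. It is connected, because each $\gamma$ is joined to each $\gamma s_n$ by a path. With $x_\gamma=\gamma(0)$ and the identity as root, it is a unimodular configuration, as verified in Section~\ref{sec:perc}.

The degree of the identity is at most $3+\sum_nN_n$, where $N_n=|\pi_n^{-1}(1)|$. By mass transport $\E[N_n]=1$, and $N_n\ne0$ with probability $2^{-n}$. For $0<p<1$, H\"older's inequality gives $\E[N_n^p]\le2^{-n(1-p)}$. Since $t\mapsto t^p$ is subadditive, $\E[\deg(\rho)^p]<\infty$. \qed

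\section{Applications}

\subsection{Proof of Theorem \ref{thm:poly}}
For (1), let $G$ be the face-adjacency graph. Each face $f$ has finite hyperbolic area, so we may choose a uniform point $x_f\in f$, independently for different faces. This gives a unimodular configuration of finite mean degree. All its points lie in a half-space, so $\Lambda\ne\Sp$. By Theorem~\ref{thm:main}, $\Lambda$ has zero area.

It remains to see that $\Lambda(P)\subset\Lambda$. Suppose that distinct vertices of $P$ converge to $\xi$. After passing to a subsequence, they belong to distinct faces $f_n$, and then $d(0,f_n)\to\infty$. A convex set at distance $t$ from $0$ lies in a half-space of Euclidean diameter $O(e^{-t})$. Hence $x_{f_n}\to\xi$.

For (2), the tangency points on the boundary of each disk are distinct, and there are at least three of them. Choose $x_v$ uniformly in the ideal polygon they span. The disks have disjoint interiors, so only finitely many have diameter above any given positive number. It follows that $x$ is proper and that $\Lambda$ is the accumulation set of the disks. This set misses the interior of every disk, so it has zero area by Theorem~\ref{thm:main}. \qed

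\subsection{Proof of Theorem \ref{thm:perc}}\label{sec:perc}
Let $G_\gamma$ be the component of $\gamma$ in $\omega$. The map $x$ is proper because $\Gamma$ is discrete. Given a transport $F$, put
\[
\bar F(\gamma,\gamma')=\E\bigl[\mathbf 1_{\{\gamma'\in G_\gamma\}}F(G_\gamma,x,\gamma,\gamma')\bigr].
\]
This function is invariant under the diagonal left action of $\Gamma$, so
\[
\sum_\gamma\bar F(1,\gamma)=\sum_\gamma\bar F(\gamma^{-1},1)=\sum_\gamma\bar F(\gamma,1).
\]
Thus $(G_1,x,1)$ is unimodular, and Theorem~\ref{thm:main} applies to it. By invariance, the conclusion holds almost surely for all the countably many components. \qed

\subsection{Proof of Theorem \ref{thm:conf}}
Here we use the upper half-space model $\C\times(0,\infty)$. Let $\Gamma$ be the given Fuchsian group, and let $G$ be a Cayley graph of $\Gamma$. For $\gamma\in\Gamma$, let $M_\gamma$ be the M\"obius transformation with the same $2$-jet at $0$ as $\varphi\circ\gamma$. Put $x_\gamma=M_\gamma(0,1)$.

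Up to an isometry, $x$ depends only on the Schwarzian derivative of $\varphi$. Replacing $\varphi$ by $\varphi\circ\gamma_0$ replaces $x_\gamma$ by $x_{\gamma_0\gamma}$. The computation of Section~\ref{sec:perc} therefore shows that $(G,x,1)$ satisfies \eqref{eq:mtp}.

Let $\Omega=\varphi(\D)$ and $\delta(w)=\dist(w,\partial\Omega)$. Write $\varphi\circ\gamma(z)=w+c(z+az^2+\cdots)$. Then $M_\gamma(z)=w+cz/(1-az)$, and
\[
x_\gamma=\Bigl(w-\frac{c\,\bar a}{1+|a|^2},\ \frac{|c|}{1+|a|^2}\Bigr).
\]
The Bieberbach and Koebe estimates give $|a|\le2$ and $\delta(w)\le|c|\le4\delta(w)$. So $x_\gamma$ lies within a bounded distance of $\Phi(\gamma(0))$, where
\[
\Phi(z)=\bigl(\varphi(z),\,\delta(\varphi(z))\bigr).
\]
The map $\Phi:\D\to\HH$ is proper, and its set of accumulation points at infinity is the boundary of $\Omega$ in the sphere. By the Koebe estimate it is Lipschitz for the hyperbolic metrics. As $\Gamma$ acts properly and cocompactly on $\D$, the map $x$ is proper and $\Lambda=\partial\Omega$. This is not the whole sphere, so it has zero area by Theorem~\ref{thm:main}. \qed

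\section{Related topics}

We close with three questions that this paper does not settle.

\medskip
\paragraph{\emph{\textbf{1. An area inequality}}}
Let $T_P$ be the geometric characteristic of \cite{GLWZ1}, and suppose that $\Lambda(P)$ has more than two points. Is the mean Poincar\'e area of $\Sp\setminus\Lambda(P)$ per face at most $-2\,\E[T_P(f_\rho)]$? This would be the unimodular form of the Bers area inequality.

\medskip
\paragraph{\emph{\textbf{2. Rigidity in the multi-ended case}}}
By Theorem~\ref{thm:poly}, an orientation-preserving quasiconformal homeomorphism of $\Sp$ that is conformal off $\Lambda(P)$ is a M\"obius transformation. Suppose that $\Lambda(P)$ is totally disconnected. Is $P$ determined, among polyhedra with totally disconnected limit set, by its combinatorics and dihedral angles?

\medskip
\paragraph{\emph{\textbf{3. Convergence of rays}}}
Benjamini--Lyons--Schramm \cite{BLS15} proved that every ray of an invariant forest in a lattice of the hyperbolic plane converges to a boundary point, and they asked about higher dimensions. Our method controls the limit set only up to sets of zero area, and it does not answer their question in $\HH$.

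\end{document}
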